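\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{Definition}{Definition}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\QI}{QI}
\newcommand{\D}{\mathbf D}
\newcommand{\R}{\mathbf R}
\newcommand{\bdy}{\partial}
\newcommand{\cH}{\check H}
\newcommand{\rH}{\widetilde H}

\title{The homotopy type of the boundary of a\\ surface group extension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a word hyperbolic extension of a closed surface group by a
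nonabelian free group. We prove that every homotopy equivalence from
$\bdy\Gamma$ to the boundary of any hyperbolic group is a homeomorphism, and is
induced by a commensuration modulo a finite kernel. Thus the homotopy type of
$\bdy\Gamma$ determines $\Gamma$ up to finite groups, although all of these
boundaries have the same shape. The free group may be replaced by any group $H$,
one-ended or not, for which some reduced \v Cech class of $\bdy H$ survives on a
proper closed subset. When $\dim\bdy H\le1$ this gives a dichotomy: either
$\bdy\Gamma$ is a homotopy sphere, or $\Gamma$ is rigid in the above sense. The
proofs use Cannon--Thurston maps, local cohomology and veering triangulations.
\end{abstract}

\section{Introduction}

Fix a closed orientable surface $\Sigma$ of genus at least $2$, put
$N=\pi_1(\Sigma)$, and let $\Mod(\Sigma)=\Out(N)$ be the extended mapping class
group. The preimage in $\Aut(N)$ of a subgroup $H<\Mod(\Sigma)$ is an extension
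$$1\to N\to\Gamma_H\to H\to1.$$
It is word hyperbolic exactly when $H$ is \emph{convex cocompact}
\cite{FM2,Ha,MS}. Up to a finite normal subgroup, every hyperbolic group with a
normal closed surface subgroup has this form. The free convex cocompact groups
are called \emph{Schottky groups}.

Farb and Mosher \cite{FM1} proved that if $H$ is a Schottky group of rank at
least $2$, then every quasi-isometry of $\Gamma_H$ comes from a commensuration,
and $\Gamma_H$ has finite index in its quasi-isometry group. They also proposed
the study of surface group extensions in general. Mosher \cite{Mo} treated
quasi-isometries which are assumed to respect the fibers, and Margolis
\cite{Ma} treated many quotients with infinitely many ends.

Theorems of this kind concern the Gromov boundary together with its
quasisymmetric structure. The topology of the boundary usually carries far less
information, since spheres, carpets and Menger curves each bound many unrelated
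groups. Kapovich and Kleiner \cite{KK} did construct hyperbolic groups which are
\emph{topologically rigid}, in that they account for all homeomorphisms of their
boundaries. For the groups $\Gamma_H$ the boundary has been regarded as hard to
work with; see \cite[\S1.1]{Mj}. We will see that it remembers the group even
after it has been deformed by a homotopy equivalence.

\subsection*{Statement of results}

Our hypothesis on $H$ involves only the topology of $\bdy H$. Cohomology always
means \v Cech cohomology with integer coefficients.

\begin{Definition}
A compact metrizable space $Z$ \emph{has small cycles} if there are $j\ge0$ and a
proper closed subset $A\subset Z$ such that the restriction map
$\rH^j(Z)\to\rH^j(A)$ on reduced cohomology is nonzero.
\end{Definition}

The boundary of a hyperbolic group $H$ has small cycles if $H$ has infinitely
many ends, and in particular if $H$ is free of rank at least $2$. It also has
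them if it is one-dimensional and not a circle, or if it is a Menger or
Sierpi\'nski compactum of any dimension (Lemma~\ref{lem:examples}).

\begin{theorem}[Classification]\label{thm:class}
Let $H_i<\Mod(\Sigma_i)$, $i=1,2$, be convex cocompact, and suppose that
$\bdy H_1$ has small cycles. The following are equivalent.
\begin{enumerate}
\item $\bdy\Gamma_{H_1}$ and $\bdy\Gamma_{H_2}$ are homotopy equivalent.
\item $\bdy\Gamma_{H_1}$ and $\bdy\Gamma_{H_2}$ are homeomorphic.
\item $\Gamma_{H_1}$ and $\Gamma_{H_2}$ are quasi-isometric.
\item $\Gamma_{H_1}$ and $\Gamma_{H_2}$ have isomorphic subgroups of finite index.
\end{enumerate}
\end{theorem}

In fact the second group can be an arbitrary hyperbolic group, and the given
homotopy equivalence is already algebraic.

\begin{theorem}[Homotopy rigidity]\label{thm:rigid}
Let $H$ be convex cocompact and suppose that $\bdy H$ has small cycles. Let
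$\Gamma'$ be any word hyperbolic group, and let
$f\colon\bdy\Gamma_H\to\bdy\Gamma'$ be a homotopy equivalence. Then $f$ is a
homeomorphism. Moreover, there is a finite normal subgroup $F<\Gamma'$ such that
$f$ is the boundary map of an isomorphism between finite index subgroups of
$\Gamma_H$ and $\Gamma'/F$.
\end{theorem}

\paragraph{Remark.} Some hypothesis is needed. If $H$ is infinite cyclic or a
closed surface group, then $\bdy\Gamma_H$ is homotopy equivalent to $S^2$ or
$S^3$. Up to finite index these are the only exceptions with $\dim\bdy H\le1$
(Corollary~\ref{cor:dichotomy}). We prove no rigidity theorem for
surface-by-surface groups, and in higher dimensions we leave open the case where
$\bdy H$ has no small cycles but is not a sphere.

\paragraph{Commensurations and homotopy equivalences.}
Write $\Comm(\Gamma)$ for the abstract commensurator of a group $\Gamma$, and
$\QI(\Gamma)$ for its quasi-isometry group. Write $\mathcal E(X)$ for the group
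of homotopy classes of self homotopy equivalences of a space $X$. The two
theorems above are consequences of the following one.

\begin{theorem}[Computation of $\mathcal E(\bdy\Gamma_H)$]\label{thm:main}
Let $H$ be convex cocompact and suppose that $\bdy H$ has small cycles. Then the
only map $\bdy\Gamma_H\to\bdy\Gamma_H$ homotopic to the identity is the
identity. The natural homomorphisms
$$\Comm(\Gamma_H)\to\QI(\Gamma_H)\to\Homeo(\bdy\Gamma_H)\to
\mathcal E(\bdy\Gamma_H)$$
are all isomorphisms, and $\Gamma_H$ has finite index in each of these groups.
\end{theorem}

For Schottky groups, the first isomorphism and the finiteness of the index in
$\QI(\Gamma_H)$ are due to Farb and Mosher \cite{FM1}. We do not use their
theorem. Their description of $\Comm(\Gamma_H)$ by means of an orbifold now also
describes $\mathcal E(\bdy\Gamma_H)$.

\subsection*{Outline of the proof of Theorem \ref{thm:main}}

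The Cannon--Thurston map $S^1\to\bdy\Gamma_H$ collapses one lamination
$\Lambda_z$ for each $z\in\bdy H$. In \S\ref{sec:model} we extend it to the join
$S^1*\bdy H$, a book with one page for each $z$, so that all point preimages are
convex sets. For cyclic $H$ this is the picture of Cannon and Thurston
\cite{CT}, in which two discs are glued to form a sphere.

In \S\ref{sec:local} we use this model to compute cohomology near a point of
$\bdy\Gamma_H$. Near the image of a leaf of $\Lambda_z$ one sees a suspension of
a neighborhood of $z$. Small cycles in that suspension link exactly those pairs
of points which the leaf separates, and they also determine $z$. This step takes
the place of the coarse topology in \cite{FM1}.

In \S\ref{sec:maps} we deduce that a homotopy of the identity cannot move the
image of a complementary polygon of $\Lambda_z$, and so cannot move any point.
The idea of pinning a point by small essential cycles comes from the study of
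wild one-dimensional spaces \cite{CC,Ed}. We also deduce that every
homeomorphism lifts to the circle and permutes the laminations. In
\S\ref{sec:periodic} the veering triangulation controls the homeomorphisms
preserving a periodic pair of laminations. The proofs of the three theorems are
completed in \S\ref{sec:end}.

\section{Preliminaries}

Throughout, $H$ is an infinite convex cocompact subgroup of $\Mod(\Sigma)$, and
we write
$$\Gamma=\Gamma_H,\qquad X=\bdy\Gamma,\qquad Z=\bdy H,\qquad S^1=\bdy N.$$

\subsection{Convex cocompact groups}\label{sec:cc}

We use the following facts from \cite{FM2,KL}. The group $H$ is hyperbolic, and
$Z$ embeds $H$-equivariantly in the space of projective measured laminations.
Each $z\in Z$ is minimal, filling and uniquely ergodic, so distinct points of
$Z$ have distinct supports. Any two distinct points of $Z$ are the ending
foliations of a Teichm\"uller geodesic. The union of these geodesics, called the
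\emph{weak hull}, lies in a bounded neighborhood of an $H$-orbit. An infinite
order element of $H$ is pseudo-Anosov, and its invariant laminations are its two
fixed points in $Z$.

\subsection{Cells}

Choose a hyperbolic metric on $\Sigma$. Let $\D$ be the closed Klein disc, with
boundary $S^1$, so that geodesics are straight chords. Let $\Lambda_z$ be the
lift to the open disc of the geodesic lamination which supports $z$. A
\emph{$z$-cell} is a subset of $\D$ of one of three kinds:
\begin{itemize}
\item a \emph{polygon}, meaning the closure of a complementary region of
$\Lambda_z$;
\item the closure of a leaf of $\Lambda_z$ which is not a side of a polygon;
\item a point of $S^1$ lying in no cell of the first two kinds.
\end{itemize}
Cells of the first two kinds are \emph{proper}. The \emph{vertices} of a cell are
its points on $S^1$. Polygons exist for every $z$, and each has finitely many,
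and at least three, vertices.

\begin{lemma}\label{lem:cells}
\begin{enumerate}
\item For each $z$ the $z$-cells partition $\D$, and each is the convex hull of
its vertices. A chord which crosses no leaf of $\Lambda_z$ lies in a $z$-cell.
\item If $z\ne w$, a proper $z$-cell and a proper $w$-cell have no common
vertex. A fixed point of a nontrivial element of $N$ is not a vertex of any
proper cell.
\item If $z_n\to z$, every leaf of $\Lambda_z$ is a limit of leaves of
$\Lambda_{z_n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the usual structure of a minimal filling lamination \cite{CB}. For
(2), every half-leaf of such a lamination is dense in it, and asymptotic rays
have the same accumulation set in $\Sigma$. Part (3) is lower semicontinuity of
the support of a measure.
\end{proof}

\subsection{The Cannon--Thurston map}

The group $\Gamma<\Aut(N)$ acts faithfully on $S^1$, and it permutes the
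laminations $\Lambda_z$ through the action of $H$ on $Z$. Mitra constructed the
following map and described its fibers algebraically. Mj and Rafi identified
that description with the geodesic laminations.

\begin{theorem}[\cite{Mi1,Mi2,MR}]\label{thm:CT}
The inclusion $N\to\Gamma$ extends to a continuous $\Gamma$-equivariant
surjection $c\colon S^1\to X$. Two points of $S^1$ have the same image if and
only if they are vertices of a common $z$-cell for some $z\in Z$.
\end{theorem}

Let $I\subset S^1$ be the set of points which are not vertices of any proper
cell. It is dense, by Lemma~\ref{lem:cells}(2). We identify $I$ with its image
$c(I)\subset X$, which is the set of points having a single preimage. For
$x\in X-I$, the set $c^{-1}(x)$ is the vertex set of a unique proper cell $P_x$,
and $P_x$ is a $z$-cell for a unique $z$. We write $z=z(x)$ and call it the
\emph{page} of $x$.

\subsection{Small cycles}

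We use four standard properties of \v Cech cohomology of metrizable spaces
\cite[Chapter 6]{Sp}. It is homotopy invariant. Open covers have
Mayer--Vietoris sequences. A reduced class vanishes on some neighborhood of any
given point. Finally, by the Vietoris--Begle theorem, a closed continuous
surjection whose fibers are compact and contractible induces an isomorphism.

\begin{lemma}\label{lem:examples}
The space $Z$ has small cycles in each of the following cases.
\begin{enumerate}
\item $H$ has infinitely many ends.
\item $\dim Z=n\ge1$ and $Z$ properly contains an $n$-sphere.
\item $\dim Z=1$ and $Z$ is not a circle.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (1), take $j=0$ and let $A$ consist of two points in different
components. In case (2), let $A$ be the sphere. Since $\cH^{n+1}(Z,A)=0$,
restriction in degree $n$ is onto. In case (3), if $Z$ is disconnected we are in
case (1). Otherwise $Z$ is a Peano continuum without cut points \cite{BM,Sw}, so
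it contains a circle and we are in case (2).
\end{proof}

\emph{From here until \S\ref{sec:closing} we assume that $Z$ has small cycles,
and we fix $j$ and $A$ as in the definition.} Then $Z$ has more than two points,
so $H$ is nonelementary. For $W\subset Z$ put
$$K_Z(W)=\ker\bigl(\rH^j(Z)\to\rH^j(W)\bigr),\qquad K_Z(\emptyset)=\rH^j(Z).$$
The dynamics of $H$ spread small cycles everywhere.

\begin{lemma}\label{lem:spread}
If $W,W'\subset Z$ are open and $W\not\subset\overline{W'}$, then
$K_Z(W')\not\subset K_Z(W)$. In particular $K_Z(W)\ne\rH^j(Z)$ for every
nonempty open $W$.
\end{lemma}

\begin{proof}
Choose $\phi\in\rH^j(Z)$ which is nonzero on $A$. Pairs of fixed points of
infinite order elements are dense in $Z\times Z$. So there is $h\in H$ with
attracting point in $W-\overline{W'}$ and repelling point outside $A$. The class
$\phi$ vanishes on a neighborhood $O$ of the repelling point. For large $n$ we
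have $h^nA\subset W$ and $h^{-n}\overline{W'}\subset O$. Then $(h^{-n})^*\phi$
vanishes on $W'$ but not on $W$.
\end{proof}

\section{A model for the boundary}\label{sec:model}

Let $Y$ be the quotient of $\D\times Z$ in which $\{a\}\times Z$ is collapsed to
a point for each $a\in S^1$. This is the join $S^1*Z$, a compact metrizable space
which contains $S^1$. Define $p\colon Y\to X$ by
$$p(y,z)=c(a),\qquad\text{where $a$ is a vertex of the $z$-cell containing $y$.}$$
By Theorem~\ref{thm:CT} the choice of $a$ does not matter. For $y\in S^1$ the
value is $c(y)$ for every $z$. So $p$ is well defined and extends $c$.

\begin{proposition}[The model]\label{prop:model}
The map $p$ is a continuous surjection. Its fiber over $x\in I$ is the single
point $x\in S^1$, and its fiber over $x\notin I$ is $P_x\times\{z(x)\}$.
Consequently:
\begin{enumerate}
\item every neighborhood of $p^{-1}(x)$ contains $p^{-1}(U)$ for some open
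neighborhood $U$ of $x$;
\item $p^*\colon\cH^*(U)\to\cH^*(p^{-1}U)$ is an isomorphism for every open
$U\subset X$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $(y_n,z_n)\to(y,z)$ in $\D\times Z$, and let $V_n$ be the vertex set of the
$z_n$-cell containing $y_n$. It suffices to prove convergence of $p(y_n,z_n)$ to
$p(y,z)$ along a subsequence, so assume that $V_n$ converges to a closed set $V$
in the Hausdorff metric. Then $y$ lies in the convex hull of $V$. By continuity
of $c$, the map $c$ is constant on $V$, with value $\lim p(y_n,z_n)$.

No leaf of $\Lambda_z$ crosses a chord joining two points of $V$. Otherwise, by
Lemma~\ref{lem:cells}(3), a leaf of $\Lambda_{z_n}$ would cross a chord joining
two points of $V_n$ for large $n$. By Lemma~\ref{lem:cells}(1), the set $V$
therefore lies in a single $z$-cell. This cell is convex, so it contains $y$.
Hence $c$ takes the value $p(y,z)$ on $V$, and $p$ is continuous.

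The description of the fibers follows from Theorem~\ref{thm:CT} and
Lemma~\ref{lem:cells}(2). Since $Y$ is compact, $p$ is closed, which gives (1).
The fibers are compact convex sets, so (2) is the Vietoris--Begle theorem.
\end{proof}

\section{Cohomology remembers the laminations}\label{sec:local}

Fix distinct points $a,a'\in I$, and put
$$X_{aa'}=X-\{a,a'\},\qquad M=\cH^{j+1}(X_{aa'}).$$
In this section, neighborhoods of points of $X_{aa'}$ are open subsets of
$X_{aa'}$. For such a set $U$ put
$$K(U)=\ker\bigl(M\to\cH^{j+1}(U)\bigr).$$
We say that $x\in X_{aa'}$ \emph{separates} $a$ and $a'$ if $c^{-1}(x)$ meets
both components of $S^1-\{a,a'\}$. Equivalently, $a$ and $a'$ lie in different
components of $S^1-c^{-1}(x)$. Our aim is to express this relation, and the page
of $x$, in terms of the subgroups $K(U)$.

\subsection{The local computation}

Let $SZ$ be the suspension of $Z$, with suspension coordinate $t\in[-1,1]$.
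Choose a homeomorphism $\D-\{a,a'\}\cong\R\times[-1,1]$, and let $\theta$ be its
second coordinate. The two arcs of $S^1-\{a,a'\}$ are the sets $\theta=\pm1$.
Then
$$p^{-1}(X_{aa'})=Y-\{a,a'\}\cong\R\times SZ,$$
and the projection $r(y,z)=(\theta(y),z)$ to $SZ$ is a homotopy equivalence.
Using $p$, $r$ and the suspension isomorphism, we identify
$$M=\cH^{j+1}(SZ)=\rH^j(Z).$$

\begin{lemma}\label{lem:local}
Let $x\in X_{aa'}$.
\begin{enumerate}
\item If $x$ does not separate $a$ and $a'$, then $K(U)=M$ for some neighborhood
$U$ of $x$.
\item If $x$ separates them and $W$ is an open neighborhood of $z(x)$, then
$K_Z(W)\subset K(U)$ for some neighborhood $U$ of $x$.
\item If $x$ separates them and $U$ is a neighborhood of $x$, then
$K(U)\subset K_Z(W)$ for some open neighborhood $W$ of $z(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The fiber $p^{-1}(x)$ misses one of the two arcs, so its image under $r$
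misses one pole of $SZ$. By Proposition~\ref{prop:model}(1), the same holds for
$p^{-1}(U)$ when $U$ is small. The complement of a pole is contractible, so every
class of $M$ vanishes on $p^{-1}(U)$. By Proposition~\ref{prop:model}(2) it
vanishes on $U$.

(2) Consider the open set
$$O=\{(t,w)\in SZ:\ w\in W\text{ or }|t|>1/2\}.$$
It is the union of the open sets $O\cap\{t>-1/2\}$ and $O\cap\{t<1/2\}$. These
contract to the two poles along the suspension lines, and they meet in
$(-1/2,1/2)\times W$. Compare the resulting Mayer--Vietoris sequence with the one
for the cover of $SZ$ by $\{t>-1/2\}$ and $\{t<1/2\}$. This identifies the
restriction $\cH^{j+1}(SZ)\to\cH^{j+1}(O)$ with $\rH^j(Z)\to\rH^j(W)$.

The open set $r^{-1}(O)$ contains $p^{-1}(x)=P_x\times\{z(x)\}$, so it contains
$p^{-1}(U)$ for some $U$. A class in $K_Z(W)$ vanishes on $O$, hence on
$p^{-1}(U)$, hence on $U$.

(3) Choose vertices $b,b'$ of $P_x$ with $\theta(b)=-1$ and $\theta(b')=1$. The
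set $[b,b']\times\{z(x)\}$ lies in $p^{-1}(x)$. By compactness, there is a closed
neighborhood $C$ of $z(x)$ such that the image of $[b,b']\times C$ in $Y$ lies in
$p^{-1}(U)$. This image is a copy of the suspension $SC$.

The restriction of $\theta$ to $[b,b']$ is homotopic rel endpoints to an affine
homeomorphism onto $[-1,1]$. So the restriction of $r$ to our copy of $SC$ is
homotopic to the inclusion $SC\to SZ$. A class in $K(U)$ therefore vanishes on
$SC$, and so lies in $K_Z(C)$. Take $W$ to be the interior of $C$.
\end{proof}

\subsection{Leaves and pages are topological}

For $x,y\in X_{aa'}$ write $x\preceq y$ if for every neighborhood $U'$ of $y$
there is a neighborhood $U$ of $x$ with $K(U')\subset K(U)$. This relation
depends only on the topological space $X_{aa'}$.

\begin{proposition}[Leaves and pages detected]\label{prop:detect}
Let $x,y\in X_{aa'}$.
\begin{enumerate}
\item The point $x$ separates $a$ and $a'$ if and only if $K(U)\ne M$ for every
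neighborhood $U$ of $x$.
\item Suppose that $x$ separates $a$ and $a'$. Then $x\preceq y$ if and only if
$y$ separates $a$ and $a'$ and $z(y)=z(x)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) follows from Lemma~\ref{lem:local}(1),(3) and the last sentence of
Lemma~\ref{lem:spread}.

For (2), suppose first that $y$ separates and has the same page as $x$. Given
$U'$, apply Lemma~\ref{lem:local}(3) at $y$ and then Lemma~\ref{lem:local}(2) at
$x$. This gives $K(U')\subset K_Z(W)\subset K(U)$, so $x\preceq y$.

Conversely, suppose that $x\preceq y$. By (1), the point $y$ separates. If
$z(y)\ne z(x)$, choose an open $W'\ni z(y)$ whose closure misses $z(x)$. Apply in
turn Lemma~\ref{lem:local}(2) at $y$, the relation $x\preceq y$, and
Lemma~\ref{lem:local}(3) at $x$. We obtain
$$K_Z(W')\subset K(U')\subset K(U)\subset K_Z(W)$$
for some open $W\ni z(x)$. This contradicts Lemma~\ref{lem:spread}.
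\end{proof}

\begin{corollary}\label{cor:I}
A point $x\in X$ belongs to $I$ if and only if every open neighborhood $U$ of $x$
contains an open neighborhood $U'$ of $x$ such that
$\cH^{j+1}(U)\to\cH^{j+1}(U')$ is zero.
\end{corollary}

\begin{proof}
Let $x\in I$. In $Y$ the point $x$ has arbitrarily small contractible open
neighborhoods, each the product of an arc and an open cone on $Z$. Choose one
inside $p^{-1}(U)$, and choose $U'$ whose preimage it contains.
Proposition~\ref{prop:model}(2) shows that the restriction is zero.

Let $x\notin I$. Since $I$ is dense in $S^1$, the point $x$ separates some pair
$a,a'\in I$. By Proposition~\ref{prop:detect}(1), the condition fails for
$U=X_{aa'}$.
\end{proof}

\section{Homotopies and homeomorphisms}\label{sec:maps}

\subsection{Homotopies of the identity}

\begin{proposition}[Homotopies are constant]\label{prop:homotopy}
If $F\colon X\times[0,1]\to X$ is continuous and $F_0$ is the identity, then
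every $F_t$ is the identity.
\end{proposition}

\begin{proof}
Let $x$ be a point for which $P_x$ is a polygon. Choose $a_1,a_2,a_3\in I$ in
three different components of $S^1-c^{-1}(x)$. Then $x$ separates each pair of
the $a_i$.

No other point $y$ with $z(y)=z(x)$ has this property. Indeed, $P_y$ is disjoint
from $P_x$, so its vertices lie in a single component $J$ of $S^1-c^{-1}(x)$. The
connected set $S^1-J$ misses $c^{-1}(y)$ and contains at least two of the $a_i$.

Now suppose that the track $F(\{x\}\times[0,t])$ misses $a_1,a_2,a_3$, and put
$y=F_t(x)$. Let $a,a'$ be any two of the $a_i$, and let $U'\subset X_{aa'}$ be a
neighborhood of $y$. Choose a neighborhood $U$ of $x$ with
$$F(U\times[0,t])\subset X_{aa'},\qquad F_t(U)\subset U'.$$
The inclusion $U\to X_{aa'}$ is homotopic to a map which factors through $U'$, so
$K(U')\subset K(U)$. Thus $x\preceq y$ in $X_{aa'}$. By
Proposition~\ref{prop:detect}(2), the point $y$ has the same page as $x$ and
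separates each pair of the $a_i$. Hence $y=x$.

So the track of $x$ stays at $x$ until it first meets $\{a_1,a_2,a_3\}$. By
continuity it never meets this set, and $F_t(x)=x$ for all $t$. Vertices of
polygons are dense in $S^1$, because $N$ acts minimally. The points $x$ we have
considered are therefore dense in $X$, and $F_t$ is the identity.
\end{proof}

\begin{corollary}\label{cor:equiv}
Every homotopy equivalence $X\to X$ is a homeomorphism, and homotopic
homeomorphisms of $X$ are equal.
\end{corollary}

\begin{proof}
If $g$ is a homotopy inverse of $f$, then $fg$ and $gf$ are the identity. If $f$
and $f'$ are homotopic homeomorphisms, then $f^{-1}f'$ is the identity.
\end{proof}

\subsection{Lifting to the circle}

\begin{proposition}[Laminations respected]\label{prop:lift}
For each homeomorphism $f$ of $X$ there is a unique homeomorphism $\tilde f$ of
$S^1$ with $c\tilde f=fc$. There is a permutation $\sigma$ of $Z$ such that
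$\tilde f$ carries the vertex sets of the $z$-cells to those of the
$\sigma(z)$-cells, for every $z$.
\end{proposition}

\begin{proof}
By Corollary~\ref{cor:I} we have $f(I)=I$. Any lift agrees with $f$ on the dense
set $I$, which gives uniqueness. For distinct $a,a'\in I$, the map $f$ restricts
to a homeomorphism $X_{aa'}\to X_{f(a)f(a')}$. So by
Proposition~\ref{prop:detect}(1),
\begin{equation}\label{eq:sep}
x\text{ separates }a,a'\quad\Longleftrightarrow\quad
f(x)\text{ separates }f(a),f(a').
\end{equation}

We claim that $f|_I$, viewed as a map to $S^1$, has a limit at each $s\in S^1$.
If not, there are sequences $a_n,a_n'\to s$ in $I$ such that $f(a_n)\to b$ and
$f(a_n')\to b'$ in $S^1$, with $b\ne b'$. By continuity,
$c(b)=c(b')=f(c(s))$. Hence $b$ and $b'$ are vertices of a proper $z$-cell for
some $z$.

Choose $w\ne z$. By Lemma~\ref{lem:cells}(1),(2), a leaf of $\Lambda_w$ crosses
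the chord $[b,b']$. Let $y\in X$ be the image of the endpoints of this leaf. Then
$y$ separates $f(a_n)$ and $f(a_n')$ for large $n$. Also $y\ne f(c(s))$, since
these points have different pages. Put $x=f^{-1}(y)$. Then $s\notin c^{-1}(x)$,
so for large $n$ the points $a_n$ and $a_n'$ lie in the same component of
$S^1-c^{-1}(x)$. This contradicts \eqref{eq:sep} and proves the claim.

Thus $f|_I$ extends to a continuous map $\tilde f\colon S^1\to S^1$, and
$c\tilde f=fc$ by density. The same construction for $f^{-1}$ gives the inverse
of $\tilde f$. In particular $\tilde f$ permutes the fibers of $c$.

It remains to show that distinct points $x,y$ with the same page have images
with the same page. The vertices of $P_y$ lie in one component $J$ of
$S^1-c^{-1}(x)$, and those of $P_x$ lie in one component $J'$ of
$S^1-c^{-1}(y)$. Choose $a\in I-J$ and $a'\in I-J'$, which is possible since $I$
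is dense and both cells are proper. Then $a\in J'$ and $a'\in J$, so both $x$ and
$y$ separate $a$ and $a'$.

By Proposition~\ref{prop:detect}(2) we have $x\preceq y$ in $X_{aa'}$. Therefore
$f(x)\preceq f(y)$ in $X_{f(a)f(a')}$. By \eqref{eq:sep} and the same
proposition, $z(f(x))=z(f(y))$. Applying this to $f^{-1}$ as well gives the
permutation $\sigma$.
\end{proof}

Put $G=\Homeo(X)$. The map $f\mapsto\tilde f$ is an injective homomorphism, so we
regard $G$ as a group of homeomorphisms of $S^1$ which permutes the pages. By
equivariance of $c$, it contains $\Gamma$ with its usual action on $S^1$.

\section{Periodic pages}\label{sec:periodic}

Choose an orientation preserving pseudo-Anosov element $\varphi\in H$, with fixed
points $z,w\in Z$. Let $B_0<\Gamma$ be the preimage of $\langle\varphi\rangle$,
and let $B<G$ be the subgroup fixing both of the pages $z$ and $w$. Then
$B_0<B$.

Give $\widetilde\Sigma$ the singular Euclidean structure whose horizontal and
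vertical foliations are the invariant foliations of $\varphi$. A
\emph{rectangle} is an embedded rectangle with horizontal and vertical sides and
with no singular point in its interior. A maximal rectangle has exactly one
singular point in the interior of each side. We call these four points its
\emph{vertices}.

Maximal rectangles are the tetrahedra of Agol's veering triangulation \cite{Ag},
in the description given by Gu\'eritaud \cite[\S2]{Gu}. We use three facts about
this triangulation.
\begin{enumerate}
\item[(V1)] Any three vertices of a maximal rectangle are vertices of exactly one
other maximal rectangle. Two such rectangles are called \emph{adjacent}.
\item[(V2)] Any two maximal rectangles are joined by a chain of adjacent ones.
\item[(V3)] There are finitely many $B_0$-orbits of maximal rectangles.
\end{enumerate}

\begin{proposition}[Rigidity of a periodic pair]\label{prop:periodic}
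The group $B_0$ has finite index in $B$.
\end{proposition}

\begin{proof}
We first make $B$ act on $\widetilde\Sigma$. Count a singular leaf together with
all of its prongs as one leaf. Taking endpoints identifies the leaves of the two
foliations with the proper $z$-cells and the proper $w$-cells, and singular
leaves correspond to polygons \cite{Le}. A horizontal and a vertical leaf meet
exactly when their endpoint sets are linked in $S^1$, and then they meet in one
point.

An element of $B$ therefore induces a bijection of $\widetilde\Sigma$ which
preserves both foliations. Whether one leaf lies between two others can be read
from the cyclic order of their endpoints. So this bijection preserves
betweenness in both leaf spaces, and it is a homeomorphism. It permutes the
singular points and the maximal rectangles, as these are determined by the
foliations without their measures. On $B_0$ this is the usual action.

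Suppose that $h\in B$ fixes a maximal rectangle and each of its vertices. By
(V1), it fixes each adjacent rectangle and three of its vertices, hence all four.
By (V2), it fixes every singular point, since each singular point is a vertex of
some maximal rectangle. Thus $h$ preserves the vertex set of every polygon of
$\Lambda_z$. By the dynamics of $N$, every open arc of $S^1$ contains such a
vertex set. So no open arc is disjoint from its image under $h$, and $h$ is the
identity.

The stabilizer in $B$ of a maximal rectangle therefore has order at most $24$.
Together with (V3), this shows that $[B:B_0]$ is finite.
\end{proof}

\section{The endgame: computing $\mathcal E(\bdy\Gamma_H)$}\label{sec:end}

\subsection{Finite index}

\begin{proposition}\label{prop:index}
The group $\Gamma$ has finite index in $G$.
\end{proposition}

\begin{proof}
Let $L\lhd G$ be the subgroup which fixes every page, so that $N<L<B$. A
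nontrivial power of $\varphi$ fixes only two points of the infinite set $Z$.
Hence $L\cap B_0=N$, and Proposition~\ref{prop:periodic} gives
$$[L:N]\le[B:B_0]<\infty.$$
In particular $L$ is finitely generated, so it has finitely many subgroups of
index $[L:N]$. Conjugation by $G$ permutes these subgroups. So the normalizer
$G_1$ of $N$ has finite index in $G$, and it contains $\Gamma$.

An element $g\in G_1$ sends the attracting fixed point of each nontrivial
$n\in N$ to that of $gng^{-1}$. It is therefore the boundary map of the
automorphism of $N$ which it induces. Thus $G_1$ embeds in $\Aut(N)$, and
$$H<G_1/N<\Mod(\Sigma).$$

We finish as in \cite[\S7.3]{FM1}. The group $G_1/N$ permutes the supports of the
points of $Z$. By unique ergodicity it preserves $Z$ as a set of projective
measured laminations, and hence it preserves the weak hull. Fix a point $o$ of
the weak hull. By \S\ref{sec:cc}, there is $R$ such that every coset of $H$ in
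$G_1/N$ contains an element moving $o$ a distance at most $R$. Since
$\Mod(\Sigma)$ acts properly discontinuously on Teichm\"uller space, there are
finitely many such elements. So $[G_1:\Gamma]$ is finite, and so is
$[G:\Gamma]$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

The first assertion is Proposition~\ref{prop:homotopy}. By
Corollary~\ref{cor:equiv}, the map $G\to\mathcal E(X)$ is an isomorphism, and by
Proposition~\ref{prop:index} the index of $\Gamma$ in $G$ is finite.

For $g\in G$, conjugation by $g$ is an isomorphism from
$\Gamma\cap g^{-1}\Gamma g$ to $g\Gamma g^{-1}\cap\Gamma$. Both subgroups have
finite index in $\Gamma$, and the boundary map of this commensuration is $g$. So
$\Comm(\Gamma)\to G$ is onto. It is injective because $\Gamma$ acts faithfully on
$X$. Finally, $\QI(\Gamma)\to G$ is injective, as it is for every nonelementary
hyperbolic group. Hence both maps $\Comm(\Gamma)\to\QI(\Gamma)\to G$ are
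isomorphisms.\qed

\subsection{Proofs of Theorems \ref{thm:class} and \ref{thm:rigid}}

We begin with Theorem~\ref{thm:rigid}. Let $g\colon\bdy\Gamma'\to X$ be a
homotopy inverse of $f$. By Proposition~\ref{prop:homotopy}, the map $gf$ is the
identity. So $f$ is injective, $\bdy\Gamma'$ is infinite, and $\Gamma'$ is
nonelementary.

Suppose that $f$ is not onto. Choose an infinite order element
$\gamma\in\Gamma'$ whose repelling point lies outside the closed set $f(X)$. The
diameter of $\gamma^nf(X)$ tends to zero, so the map $g\gamma^nf\colon X\to X$ is
not onto for large $n$. But this map is a homotopy equivalence, which
contradicts Corollary~\ref{cor:equiv}. Hence $f$ is a homeomorphism.

Define $\rho\colon\Gamma'\to G$ by $\rho(\gamma)=f^{-1}\gamma f$. Its kernel $F$
is finite, since $\Gamma'$ is nonelementary. The group $\rho(\Gamma')$ acts
cocompactly on the space of distinct triples in $X$. The group $G$ acts properly
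discontinuously on that space, because its finite index subgroup $\Gamma$ does.
Hence $\rho(\Gamma')$ has finite index in $G$.

It follows that $\Gamma\cap\rho(\Gamma')$ has finite index both in $\Gamma$ and
in $\rho(\Gamma')\cong\Gamma'/F$. The homeomorphism $f$ is equivariant for the
resulting isomorphism of finite index subgroups, so it is the boundary map of
that isomorphism. This proves Theorem~\ref{thm:rigid}.

In Theorem~\ref{thm:class}, the implications
$(4)\Rightarrow(3)\Rightarrow(2)\Rightarrow(1)$ hold for all hyperbolic groups.
For $(1)\Rightarrow(4)$, apply Theorem~\ref{thm:rigid} with
$\Gamma'=\Gamma_{H_2}$. The finite normal subgroup $F$ meets the torsion-free
normal subgroup $\pi_1(\Sigma_2)$ trivially, so it centralizes it. Since
$F<\Aut(\pi_1(\Sigma_2))$, it is trivial.\qed

\section{Closing remarks}\label{sec:closing}

\subsection{Spheres}

Proposition~\ref{prop:model} does not use small cycles. If $Z$ is a $k$-sphere,
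it exhibits $X$ as a finite dimensional cell-like image of $Y=S^{k+2}$. Then $X$
is an ANR and $p$ is a homotopy equivalence \cite{La}. Combining this with
Lemma~\ref{lem:examples} gives the following.

\begin{corollary}\label{cor:dichotomy}
Let $H$ be an infinite convex cocompact group with $\dim\bdy H\le1$. Either
$\bdy H$ is $S^0$ or $S^1$, in which case $\bdy\Gamma_H$ is homotopy equivalent
to $S^2$ or $S^3$ respectively, or the conclusions of Theorems~\ref{thm:rigid}
and \ref{thm:main} hold for $\Gamma_H$.
\end{corollary}

\subsection{Homotopy type versus shape}

Let $H$ be a Schottky group of rank at least $2$. Then $Y$ is the double
suspension of a Cantor set, whatever the genus, the rank or the monodromy. A
cell-like map between finite dimensional compacta is a shape equivalence
\cite{La}. So all the boundaries of these groups $\Gamma_H$ have the same shape,
and hence the same \v Cech cohomology and the same pro-homotopy groups. By
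Theorem~\ref{thm:class}, two of them are homotopy equivalent only when the groups
are commensurable.

\subsection{Embeddings}

If $H_1$ and $H_2$ are Schottky groups of rank at least $2$, then every
continuous injection $\bdy\Gamma_{H_1}\to\bdy\Gamma_{H_2}$ is onto, and so is
induced by a commensuration. To see this, write $X=\bdy\Gamma_{H_2}$ and let $C$
be a proper closed subset of $X$. It misses some $a\in I$. The space $Y-\{a\}$ is
contractible, so $X-\{a\}$ is acyclic, and $\cH^2(X)\to\cH^2(C)$ is zero. This
map is also onto, since $\dim X=2$ by \cite{BM}. Hence $\cH^2(C)=0$. On the other
hand $\cH^2(\bdy\Gamma_{H_1})\cong\rH^0(\bdy H_1)\ne0$, so $C$ is not
homeomorphic to $\bdy\Gamma_{H_1}$.

\end{document}
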